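\documentclass{article}
\usepackage[hidelinks]{hyperref}
\usepackage{geometry,mathtools,amsthm,amssymb}

\newcommand{\diff}{\mathop{}\!\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\sL}{\mathsf L}
\newcommand{\eps}{\varepsilon}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\mn}[1]{[\![#1]\!]}
\newcommand{\hs}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
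\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\title{A mass gap for the two-dimensional $O(N)$ linear sigma model\\ at large finite $N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that the two-dimensional $O(N)$ linear sigma model, with neither an ultraviolet nor a volume cutoff, has a mass gap for every coupling constant and every bare mass, provided that the number $N$ of components is large enough. The threshold is polynomial in $\lambda/m^2$, where $m$ solves the gap equation. All local observables cluster at a rate close to $m$, and the two-point function has an isolated one-particle pole near $m$. The proof builds on an idea of Barashkov, Di Ges\`u, and Laarne, who control the Hessian in Bochner's identity through the lower tails of localized random Schr\"odinger operators. Their argument takes a log-Sobolev inequality for the interacting measure as an input. We replace it by a local inequality relative to the free field, whose constants depend neither on $N$ nor on the volume. The same estimates give a uniform spectral gap for the lattice Langevin dynamics, and a square-root acceleration for the kinetic dynamics that is uniform in the volume.
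\end{abstract}

\section{Introduction}

The linear sigma model is the Euclidean theory of a field $\phi\colon\R^2\to\R^N$ with formal law
\begin{equation}\label{eq:formal}
Z^{-1}\exp\left(-\int\Big(\frac12|\nabla\phi|^2+\frac{\lambda}{4N}\big(|\phi|^2-N\beta\big)^2\Big)\diff x\right)\prod_x\diff\phi(x),
\qquad \lambda>0,\quad\beta\in\R .
\end{equation}
For large $\beta$ the action is minimized on a sphere, and the classical theory has $N-1$ massless modes. The $1/N$ expansion predicts that fluctuations give all components a common positive mass, exponentially small in $\beta$~\cite{CJP}. This is one of the simplest instances of dynamical mass generation. It cannot be seen by expanding around a minimum of the action.

In the presence of an ultraviolet cutoff, mass generation at large finite $N$ is a theorem. Kupiainen~\cite{Kup1} proved it for the lattice nonlinear sigma model, and Kopper~\cite{Kop} for a regularized continuum model. Less is known once the cutoff is removed. At weak coupling the gap follows from cluster expansions~\cite{GJS}. At arbitrary coupling, Kupiainen~\cite{Kup2} showed that the $1/N$ expansion of the vacuum energy is asymptotic. Shen, Smith, Zhu, and Zhu~\cite{SSZZ} used stochastic quantization to prove convergence of the invariant measures to a free field on the torus when the mass is large. See~\cite{CLL,Cze} for related work on the hyperbolic and mean-field equations.

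The result closest to ours is due to Delgadino and Smith~\cite{DS}. They show, on the plane and for all values of the parameters, that each component converges to a massive free field as $N\to\infty$. This identifies the mass at $N=\infty$. However, an error that is small in $N$ gives no information on the decay of correlations at a fixed $N$. To our knowledge, the existence of a mass gap for the continuum model at finite $N$ and arbitrary coupling has remained open. We prove it in this paper.

Our starting point is the work of Barashkov, Di Ges\`u, and Laarne~\cite{BDL} on singular stochastic wave equations. The Hessian of a renormalized action is not bounded below uniformly in the cutoff. They observe that in Bochner's identity such a bound can be replaced by exponential moments of the lowest eigenvalue of a localized Hessian. The moments are converted into a quadratic form bound by the Nelson--Glimm--Segal (NGS) inequality, which they derive from a previously known log-Sobolev inequality for the interacting measure.

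For the $O(N)$ model no such log-Sobolev inequality is available, and it would already contain the spectral gap we are looking for. We show that it is not needed. A weighted Schwinger--Dyson identity yields a \emph{local} NGS inequality, in which the exponential moment is computed under the \emph{free} field. At large $N$ the negative part of the interaction Hessian is then small in the sense of forms. Thus the method of~\cite{BDL} can be used to produce a spectral gap instead of consuming one.

\subsection{Setting and main results}

Let $\nu_\infty$ be the law of $N$ independent Gaussian fields on $\R^2$ with covariance $(m^2-\Delta)^{-1}$, and let $\wick{\,\cdot\,}$ denote Wick ordering with respect to it. For $g\in C_c(\R^2;[0,1])$ set
\begin{equation}\label{eq:continuum}
\diff\mu_g=Z_g^{-1}\exp\left(-\frac{\lambda}{4N}\int g\,\wick{|\phi|^4}\diff x\right)\diff\nu_\infty .
\end{equation}
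The pairs $(\lambda,m)$ parametrize all the models~\eqref{eq:formal}; see Remark~\ref{rem:bare}. A dilation replaces $(\lambda,m)$ by $(\lambda/m^2,1)$, so we take $m=1$ from now on. The letters $C$ and $c$ denote positive constants that are universal unless a dependence is indicated. In particular, they never depend on $N$.

A cylinder function has the form $F=f(\phi(h_1),\dots,\phi(h_k))$ with $f\in C_b^\infty(\R^k)$ and $h_i\in C_c^\infty(\R^2;\R^N)$. Its support is the union of the supports of the $h_i$, and its gradient is $\nabla F=\sum_i\partial_if\,h_i$. We write $\norm h$ for the $L^2$ norm and
\[
\norm h_{\pm1}^2=\ip{h}{(1-\Delta)^{\pm1}h},\qquad \mn X^2=\E\norm{X}_{-1}^2,
\]
where the expectation is taken under the interacting measure being discussed.

\begin{theorem}[Mass gap]\label{thm:main}
There is a universal constant $C_0$ such that the following holds whenever $N\geq1$ and $\lambda>0$ satisfy
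\begin{equation}\label{eq:eps}
\eps\coloneqq C_0\,\lambda(1+\lambda)\,N^{-1/5}\leq\tfrac12 .
\end{equation}
\begin{enumerate}
\item[(i)] There is a probability measure $\mu_\infty$ on $\mathcal S'(\R^2;\R^N)$ such that $\int F\diff\mu_{g_k}\to\int F\diff\mu_\infty$ for every cylinder function $F$ and every sequence of cutoffs with $g_k=1$ on $B(0,k)$. It is Euclidean invariant, $O(N)$ invariant, and reflection positive.
\item[(ii)] If the supports of two cylinder functions are separated by a strip of width $r$, then for $0\leq a<\sqrt{1-\eps}$,
\[
|\Cov_{\mu_\infty}(F_1,F_2)|\leq\frac{e^{-ar}}{1-\eps-a^2}\,\mn{\nabla F_1}\,\mn{\nabla F_2}.
\]
\item[(iii)] The Osterwalder--Schrader Hamiltonian $H$ of $\mu_\infty$ has $0$ as a simple eigenvalue, and the rest of its spectrum lies in $[\sqrt{1-\eps},\infty)$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:bare}
Interpret the interaction in~\eqref{eq:formal} as $\frac{\lambda}{4N}\wick{|\phi|^4}-\frac{\lambda\beta}2\wick{|\phi|^2}$, Wick ordered at unit mass. Reordering at mass $m$ turns this action into that of~\eqref{eq:continuum}, with $g=1$, exactly when
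\[
m^2+\frac{\lambda}{4\pi}\Big(1+\frac2N\Big)\log m^2=-\lambda\beta .
\]
This gap equation has a unique solution $m>0$ for every $\beta\in\R$, and the solution has a positive limit as $N\to\infty$. Hence Theorem~\ref{thm:main} applies to every pair $(\lambda,\beta)$. In the original units, the gap is at least $m\sqrt{1-\eps}$ as soon as $N\geq C(1+\lambda/m^2)^{10}$.
\end{remark}

The two-point function $\E[\phi_i(x)\phi_j(y)]=\delta_{ij}S(x-y)$ of $\mu_\infty$ has a K\"all\'en--Lehmann representation $\hat S(p)=\int(|p|^2+t)^{-1}\varrho(\diff t)$ with a positive measure $\varrho$ on $[0,\infty)$; see~\cite[Section~6.2]{GJ}. Our second result shows that the lower bound on the gap is asymptotically sharp.

\begin{theorem}[One-particle pole]\label{thm:pole}
Let $\lambda>0$ and $1<\theta<2$. For $N\geq N_1(\lambda,\theta)$, the restriction of $\varrho$ to $[0,\theta)$ is a single atom $z\,\delta_{M^2}$, and
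\[
|M^2-1|+|z-1|\leq C_{\lambda,\theta}N^{-1/2}.
\]
In particular, the gap of $H$ lies in $[\sqrt{1-\eps},M]$.
\end{theorem}

\bigskip\noindent
Both theorems follow from estimates on a lattice, which we describe next. Let $\Lambda=(\delta\Z/L\Z)^2$ with $L\geq10$, $\delta\leq1/10$, and $L/\delta\in\mathbb N$. We write $\int\diff x$ for $\delta^2\sum_{x\in\Lambda}$, and equip $\cH=(\R^N)^\Lambda$ with the corresponding $L^2$ inner product. Gradients and Hessians of functions on $\cH$ refer to this inner product. Let $A=1-\Delta_\delta$ and $G=A^{-1}$, which we use to define $\norm\cdot_{\pm1}$. Let $\nu$ be the centred Gaussian measure on $\cH$ with covariance $G$, and let $\sigma=G(x,x)$. For any $g\colon\Lambda\to[0,1]$ we set
\begin{equation}\label{eq:lattice}
\begin{gathered}
\diff\mu=Z^{-1}e^{-V}\diff\nu,\qquad V(\phi)=\int g(x)\,v(\phi(x))\diff x,\\
v(y)=\frac{\lambda}{4N}\Big(|y|^4-2(N+2)\sigma|y|^2+N(N+2)\sigma^2\Big).
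\end{gathered}
\end{equation}
The full action is $U=\frac12\ip{\phi}{A\phi}+V$. Let $\cP$ be the class of smooth functions on $\cH$ whose derivatives of all orders grow at most polynomially, and let $\cE(f)=\int\norm{\nabla f}^2\diff\mu$. We call a subset of $\Lambda$ \emph{small} if its diameter is at most $10$.

\begin{assumption}\label{ass}
There is $\eta>0$ such that every small set $B$ admits a bounded function $Q_B\geq0$ on $\cH$ with
\begin{align}
\ip{h}{\Hess V(\phi)h}&\geq-\eta\norm h_1^2-Q_B(\phi)\norm h^2
&&\text{for all $\phi$ and all $h$ supported in $B$},\label{eq:ass1}\\
\int Q_Bf^2\diff\mu&\leq\eta\Big(\cE(f)+\int f^2\diff\mu\Big)
&&\text{for all $f\in\cP$}.\label{eq:ass2}
\end{align}
\end{assumption}

This is a variant of the localized Hessian assumption of~\cite{BDL}. We keep only the consequence~\eqref{eq:ass2} of the exponential moment bound, and we ask that it hold with a small constant. To state what it implies, we measure the variation of a weight $\omega\colon\Lambda\to(0,\infty)$ by
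\[
b(\omega)=\sum_{i=1}^2\max_{x\in\Lambda}\frac4{\delta^2}\sinh^2\Big(\frac12\log\frac{\omega(x+\delta e_i)}{\omega(x)}\Big).
\]
We also consider the kinetic Langevin dynamics
\[
\diff\phi=\pi\diff t,\qquad \diff\pi=-\nabla U(\phi)\diff t-\gamma\pi\diff t+\sqrt{2\gamma}\diff\xi,
\]
where $\gamma>0$ and $\xi$ is a standard Brownian motion in $\cH$. Its semigroup $P_t$ preserves $\mu\otimes\kappa$, where $\kappa$ is the standard Gaussian measure on $\cH$.

\begin{theorem}[Lattice criterion]\label{thm:criterion}
There is a universal constant $C_1$ such that the following holds if Assumption~\ref{ass} is satisfied with $\eps\coloneqq C_1\eta\leq1/2$.
\begin{enumerate}
\item[(i)] For $F_1,F_2\in\cP$ and every weight with $b(\omega)<1-\eps$,
\begin{equation}\label{eq:cov}
|\Cov_\mu(F_1,F_2)|\leq\frac{\mn{\omega\nabla F_1}\,\mn{\omega^{-1}\nabla F_2}}{1-\eps-b(\omega)} .
\end{equation}
In particular,
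\begin{equation}\label{eq:poincare}
(1-\eps)\Var_\mu(F)\leq\mn{\nabla F}^2\leq\cE(F).
\end{equation}
\item[(ii)] For every $f\in L^2(\mu\otimes\kappa)$ of mean zero,
\[
\norm{P_tf}_{L^2(\mu\otimes\kappa)}\leq2\exp\Big(-\frac{\gamma t}{64(1+\gamma)^2}\Big)\norm f_{L^2(\mu\otimes\kappa)} .
\]
\end{enumerate}
\end{theorem}

The assumption is verified in two steps. The first is the main new ingredient of the paper, and it requires no smallness of any kind.

\begin{theorem}[Local NGS inequality]\label{thm:ngs}
Let $N\geq1$ and $\lambda>0$. Let $B$ be small, and let $\Theta$ be a continuous, polynomially bounded function of $\phi|_B$. Then for all $f\in\cP$,
\[
\int\Theta f^2\diff\mu\leq C\,\cE(f)+\Big(C(1+\lambda)^2+\log\int e^{\Theta}\diff\nu\Big)\int f^2\diff\mu .
\]
\end{theorem}

\begin{theorem}[Spectral estimate]\label{thm:spectral}
For all $N$, $\lambda$, $L$, $\delta$, and $g$, Assumption~\ref{ass} holds with $\eta=C_2\lambda(1+\lambda)N^{-1/5}$, where $C_2$ is universal.
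\end{theorem}

We take $C_0=C_1C_2$ in~\eqref{eq:eps}, so that the two definitions of $\eps$ agree. Theorem~\ref{thm:criterion} is proved in Section~\ref{sec:generic}, and Theorems~\ref{thm:ngs} and~\ref{thm:spectral} in Section~\ref{sec:model}. In Section~\ref{sec:limit} we remove the cutoffs and prove Theorems~\ref{thm:main} and~\ref{thm:pole}.

\begin{remark}
In the original units, the overdamped lattice dynamics has a spectral gap of at least $(1-\eps)m^2$. The kinetic dynamics with $\gamma=m$ relaxes at rate at least $m/256$. Both bounds are uniform in $N$, $L$, and $\delta$ under~\eqref{eq:eps}. That condition also allows $N=1$ with $\lambda/m^2$ small. In this case we recover the acceleration found in~\cite{BDL}, which is proved there at fixed volume.
\end{remark}

\subsection{Discussion}

The parameter $N$ enters the proof in two ways. First, the interaction per unit volume has variance and lower tails of order one, although it involves $N$ fields. This fact also underlies~\cite{Kup2,DS}, where it controls the free energy or the entropy of $\mu$ itself. Theorem~\ref{thm:ngs} extends such control locally to every measure $f^2\mu$, at the price of the Dirichlet energy of $f$. Second, the Hessian of the interaction is the sum of a scalar potential of size $N^{-1/2}$ and a matrix potential that is nonnegative up to Wick ordering. Neither step uses a cluster expansion or a correlation inequality.

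Several of the tools are classical. The NGS inequality goes back to Nelson, Glimm, and Segal; see~\cite{Gross}. It was combined with a ground state transformation in semiclassical problems by Aida~\cite{Aida} and by Brooks and Di Ges\`u~\cite{BrDG}. The covariance representation is due to Helffer and Sj\"ostrand~\cite{HS}. The projection onto constant vector fields in Section~\ref{sec:pole} follows Sj\"ostrand~\cite{Sj}, and the exponential weights follow Combes and Thomas~\cite{CT}. Part~(ii) of Theorem~\ref{thm:criterion} uses the modified norm of Dolbeault, Mouhot, and Schmeiser~\cite{DMS}, and has the form of the rate that Cao, Lu, and Wang~\cite{CLW} obtained for convex potentials.

Our threshold on $N$ depends on $\lambda/m^2$, and hence grows exponentially in $\beta$. We do not prove a gap at one fixed $N$ for all $\beta$, which is expected for every $N\geq3$~\cite{Pol}. We also do not classify all Gibbs states. The exponent $1/5$ in~\eqref{eq:eps} has not been optimized.

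\section{Generic estimates on covariances and relaxation}\label{sec:generic}

Here we prove Theorem~\ref{thm:criterion}. Apart from Assumption~\ref{ass}, we use only that on a fixed lattice $V$ is a polynomial bounded below, and that $\Hess V$ is a multiplication operator bounded below.

Let $\sL=\nabla^*\nabla$ on $L^2(\mu)$. This operator is essentially self-adjoint on $C_c^\infty(\cH)$. For vector fields $X\colon\cH\to\cH$, define
\[
\cQ(X,X)=\int\Big(\norm{DX}_{\mathrm{HS}}^2+\ip{X}{(A+\Hess V)X}\Big)\diff\mu .
\]
We close this form from smooth compactly supported fields, and call the associated operator $\cL$. Its form domain contains all fields with components in $\cP$, and is preserved by multiplication with a weight. Bochner's identity states that $\norm{\sL u}_{L^2(\mu)}^2=\cQ(\nabla u,\nabla u)$ for $u\in C_c^\infty$. If $\cL$ is bounded below by a positive constant, then the Helffer--Sj\"ostrand formula~\cite{HS,Joh} gives
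\begin{equation}\label{eq:HS}
\Cov_\mu(F_1,F_2)=\int\ip{\cL^{-1}\nabla F_1}{\nabla F_2}\diff\mu,\qquad F_1,F_2\in\cP .
\end{equation}

\begin{lemma}\label{lem:form}
Under Assumption~\ref{ass}, let $\omega$ be a weight, let $X$ be in the form domain, and put $Y=\omega X$. Then, with $\eps=C_1\eta$,
\begin{equation}\label{eq:form}
\cQ(X,\omega^2X)\geq(1-\eps)\int\big(\norm{DY}_{\mathrm{HS}}^2+\norm Y_1^2\big)\diff\mu-b(\omega)\int\norm Y^2\diff\mu .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $X$ is smooth and compactly supported. Let $\sum_j\chi_j^2=1$ be the partition of unity from Appendix~\ref{app:weights}, and write $Q_j$ for the function attached to the support of $\chi_j$. Since $\Hess V$ acts by multiplication, \eqref{eq:ass1} and~\eqref{eq:partition} give
\[
\ip{Y}{\Hess V\,Y}=\sum_j\ip{\chi_jY}{\Hess V\,\chi_jY}
\geq-C\eta\norm Y_1^2-\sum_jQ_j\norm{\chi_jY}^2 .
\]
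Apply~\eqref{eq:ass2} to each scalar function $Y_i(x)$, multiply by $\delta^2\chi_j(x)^2$, and sum over $i$, $x$, and $j$. The result is
\[
\sum_j\int Q_j\norm{\chi_jY}^2\diff\mu\leq\eta\int\big(\norm{DY}_{\mathrm{HS}}^2+\norm Y^2\big)\diff\mu .
\]
Finally, $\omega$ commutes with $D$ and with $\Hess V$, so that
\[
\cQ(X,\omega^2X)=\int\Big(\norm{DY}_{\mathrm{HS}}^2+\ip{Y}{\Hess V\,Y}+\ip{\omega^{-1}Y}{A\omega Y}\Big)\diff\mu .
\]
The last term is bounded below in~\eqref{eq:CT}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}(i)]
Taking $\omega=1$ in~\eqref{eq:form} shows that $\cL\geq1-\eps$. Let $X=\cL^{-1}\nabla F_1$ and $Y=\omega X$. Then
\[
(1-\eps-b(\omega))\int\norm Y_1^2\diff\mu\leq\cQ(X,\omega^2X)=\int\ip{\omega\nabla F_1}{Y}\diff\mu
\leq\mn{\omega\nabla F_1}\Big(\int\norm Y_1^2\diff\mu\Big)^{1/2}.
\]
By~\eqref{eq:HS} the covariance equals $\int\ip{Y}{\omega^{-1}\nabla F_2}\diff\mu$, and~\eqref{eq:cov} follows.
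\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}(ii)]
In this proof, norms and inner products are those of $L^2(\mu\otimes\kappa)$. Bochner's identity and~\eqref{eq:form} give $\norm{\nabla^2u}^2\leq2\norm{\sL u}^2$ on the domain of $\sL$. The generator of $P_t$ is
\[
\cK=\pi\cdot\nabla_\phi-\nabla U\cdot\nabla_\pi+\gamma(\Delta_\pi-\pi\cdot\nabla_\pi).
\]
The space $C_c^\infty$ is a core for it~\cite[Section~5.2]{HN}, which justifies the computations below.

Let $f$ have mean zero. Let $f_0$ be its average over $\pi$, and let $f_1=f-f_0$. Define $Ju=\pi\cdot\nabla u$ for functions $u$ of $\phi$, so that $J^*J=\sL$. Put
\[
u=(1+\sL)^{-1}f_0,\qquad Rf=Ju .
\]
Then $\norm{Rf}\leq\frac12\norm{f_0}$ and $\norm{\sL u}\leq\norm{f_0}$. Integration by parts gives
\begin{align*}
\ip{\cK f}{Rf}&=\ip{f_0}{\sL u}-\ip{f_1}{\pi\cdot(\nabla^2u)\pi-\Delta u+\gamma Ju}\\
&\geq\tfrac13\norm{f_0}^2-\big(2+\tfrac\gamma2\big)\norm{f_0}\norm{f_1}.
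\end{align*}
Here we used~\eqref{eq:poincare} and the Gaussian identity $\norm{\pi\cdot(\nabla^2u)\pi-\Delta u}^2=2\norm{\nabla^2u}^2$. Next, $R\cK f=-J(1+\sL)^{-1}J^*f_1$ is orthogonal to $f_0$, so $|\ip{R\cK f}{f}|\leq\norm{f_1}^2$. The Gaussian Poincar\'e inequality gives $\ip{\cK f}{f}\leq-\gamma\norm{f_1}^2$.

Set $\alpha=\gamma/(8(1+\gamma)^2)\leq1/32$ and $\mathcal M(f)=\norm f^2-2\alpha\ip{f}{Rf}$. Along the semigroup, Young's inequality yields
\[
\frac12\frac{\diff}{\diff t}\mathcal M(f)\leq-\big(\gamma-\alpha-6\alpha(1+\gamma)^2\big)\norm{f_1}^2-\frac\alpha6\norm{f_0}^2\leq-\frac\alpha6\norm f^2 .
\]
Since $|\mathcal M(f)-\norm f^2|\leq\alpha\norm f^2$, we conclude that $\mathcal M(P_tf)\leq e^{-\alpha t/4}\mathcal M(f)$. This implies the claim.
\end{proof}

\section{The $O(N)$ model}\label{sec:model}

We record the derivatives of the potential in~\eqref{eq:lattice}:
\begin{equation}\label{eq:derivs}
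v'(y)=\frac\lambda N\big(|y|^2-(N+2)\sigma\big)y,\qquad
v''(y)=\frac\lambda N\Big[\big(|y|^2-N\sigma\big)I+2\big(y\otimes y-\sigma I\big)\Big].
\end{equation}
They satisfy
\begin{equation}\label{eq:euler}
y\cdot v'(y)-\sigma\tr v''(y)=4v(y).
\end{equation}

\subsection{The local NGS inequality}

For a nonempty set $B\subset\Lambda$, let $\omega_B=\exp(-\frac14\dist(\cdot,B))$. This weight equals $1$ on $B$ and satisfies $b(\omega_B)\leq1/4$. Fix $f\in\cP$, and define
\[
u=Z^{-1/2}e^{-V/2}f,\qquad I_B=\int\norm{\omega_B\nabla u}_{-1}^2\diff\nu .
\]
Thus $u^2\nu=f^2\mu$, and $I_B$ is a localized Fisher information of this measure relative to the free field. The first lemma bounds local observables by $I_B$. The second bounds $I_B$ by the local interaction energy.

\begin{lemma}\label{lem:gauss}
If $\Theta$ is a continuous, polynomially bounded function of $\phi|_B$, then
\[
\int\Theta f^2\diff\mu\leq8I_B+\Big(\log\int e^\Theta\diff\nu\Big)\int f^2\diff\mu .
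\]
\end{lemma}

\begin{proof}
With respect to $\norm\cdot_1$, the space $\cH$ is the orthogonal sum of $\cH_B=\{Gk:\operatorname{supp}k\subset B\}$ and $\{h:h|_B=0\}$. Under $\nu$ the two components of $\phi$ are independent standard Gaussian vectors, and $\Theta$ depends only on the first.

Freeze the second component. In the first, apply the entropy inequality and the Gaussian log-Sobolev inequality~\cite{Gross}. After integrating over the second component we obtain
\[
\int\Theta u^2\diff\nu\leq2\int|\nabla_Bu|^2\diff\nu+\Big(\log\int e^\Theta\diff\nu\Big)\int u^2\diff\nu .
\]
Here $|\nabla_Bu|$ is the supremum of $\ip{\nabla u}{Gk}$ over all $k$ supported in $B$ with $\norm k_{-1}=1$. For such $k$ we have $\omega_Bk=k$. Hence Lemma~\ref{lem:weights} gives
\[
\ip{\nabla u}{Gk}=\ip{\omega_B\nabla u}{\omega_B^{-1}G\omega_Bk}\leq2\norm{\omega_B\nabla u}_{-1}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:SD}
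Let $V_B=\int\omega_B^2\,g\,v(\phi)\diff x$. There is a universal constant $C_3>0$ such that
\[
I_B\leq C\,\cE(f)-C_3\int V_Bf^2\diff\mu .
\]
\end{lemma}

\begin{proof}
Write $\omega=\omega_B$, and consider the vector field $X=G(\omega^2\nabla V)$. Integration by parts gives
\begin{equation}\label{eq:ibp}
\int\big(\ip{X}{A\phi}-\operatorname{div}X+\ip{X}{\nabla V}\big)f^2\diff\mu=2\int f\ip{X}{\nabla f}\diff\mu .
\end{equation}
Because the weight stands to the right of $G$, the first two terms contain no commutator:
\[
\ip{X}{A\phi}=\int\omega^2g\,\phi\cdot v'(\phi)\diff x,\qquad
\operatorname{div}X=\sigma\int\omega^2g\tr v''(\phi)\diff x .
\]
By~\eqref{eq:euler} their difference is exactly $4V_B$.

Put $Y=\omega\nabla V$. Lemma~\ref{lem:weights} and $\omega\leq1$ imply
\begin{align*}
\ip{X}{\nabla V}&=\ip{\omega^{-1}G\omega Y}{Y}\geq c\norm Y_{-1}^2,\\
|\ip{X}{\nabla f}|&=|\ip{\omega^{-1}G\omega Y}{\omega\nabla f}|\leq2\norm Y_{-1}\norm{\nabla f}.
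\end{align*}
We insert these bounds in~\eqref{eq:ibp} and use Young's inequality to get
\[
\frac c2\int\norm Y_{-1}^2f^2\diff\mu\leq C\,\cE(f)-4\int V_Bf^2\diff\mu .
\]
Since $\nabla u=Z^{-1/2}e^{-V/2}(\nabla f-\frac12f\nabla V)$, we also have $I_B\leq2\cE(f)+\frac12\int\norm Y_{-1}^2f^2\diff\mu$. The two inequalities prove the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ngs}]
Let $I$ be the maximum of $I_B$ over all small sets. It is finite because the lattice is finite. Fix a small set $B$, and let $(B_j)$ be the cells from Appendix~\ref{app:weights}. We decompose
\[
V_B=\sum_jw_jV_j,\qquad w_j=\max_{B_j}\omega_B^2,\qquad V_j=\int_{B_j}\frac{\omega_B^2}{w_j}\,g\,v(\phi)\diff x .
\]
The weights satisfy $\sum_jw_j\leq C$, uniformly in $L$. For $q\geq1$, apply Lemma~\ref{lem:gauss} on $B_j$ with $\Theta=-qV_j$, and bound the exponential moment by Lemma~\ref{lem:nelson}. This gives
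\[
-\int V_jf^2\diff\mu\leq\frac8qI+Cq(1+\lambda)^2\int f^2\diff\mu .
\]
Now sum over $j$, use Lemma~\ref{lem:SD}, and maximize over $B$:
\[
I\leq C\,\cE(f)+\frac CqI+Cq(1+\lambda)^2\int f^2\diff\mu .
\]
For a sufficiently large universal $q$ the middle term can be absorbed. Therefore $I\leq C\cE(f)+C(1+\lambda)^2\int f^2\diff\mu$, and one more application of Lemma~\ref{lem:gauss} finishes the proof.
\end{proof}

\subsection{Analysis of the Hessian}

Fix a small set $B$, and let
\[
\eta_0=\lambda(1+\lambda)N^{-1/5},\qquad \ell=\log(2N),\qquad T=\eta_0\sqrt N/\lambda\geq1 .
\]
We define $Q=Q_B$ as the negative part of the lowest eigenvalue of a matrix Schr\"odinger operator:
\begin{equation}\label{eq:Q}
Q(\phi)=\max\Big(0,\ -\inf\big\{\ip{h}{\Hess V(\phi)h}+\eta_0\norm h_1^2:\ \operatorname{supp}h\subset B,\ \norm h=1\big\}\Big).
\end{equation}
This is a continuous function of $\phi|_B$, and it is bounded on each fixed lattice. By Theorem~\ref{thm:ngs}, we need its tails only under the free field.

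\begin{lemma}\label{lem:tail}
There is a universal $c_0>0$ such that $q=c_0T/(\lambda\ell)$ satisfies
\[
\log\int e^{qQ}\diff\nu\leq C+Cq\lambda\ell/N .
\]
\end{lemma}

\begin{proof}
For a multiplication operator $Y$, let $\hs Y$ be the Hilbert--Schmidt norm of $G^{1/2}YG^{1/2}$. Then
\[
|\ip{h}{Yh}|\leq\hs Y\,\norm h_1^2,\qquad
\hs Y^2=\iint G(x,y)^2\tr\big(Y(x)Y(y)\big)\diff x\diff y .
\]
By~\eqref{eq:derivs}, on $B$ we have $\Hess V=\mathsf s\,I+\mathsf m$, where
\[
\mathsf s=\frac\lambda N\,g\mathbf 1_B\,\wick{|\phi|^2},\qquad
\mathsf m=\frac{2\lambda}N\,g\mathbf 1_B\,\wick{\phi\otimes\phi}.
\]
We compute $\hs{\mathsf s}$ on scalar functions. The resulting form bound extends to $\R^N$-valued $h$ component by component, with no loss in $N$.

Let $\mathsf s_\tau$ and $\mathsf m_\tau$ be the same Wick polynomials of the regularized field $\phi_\tau$ from Appendix~\ref{app:wick}. Since $|\phi_\tau|^2$ and $\phi_\tau\otimes\phi_\tau$ are nonnegative,
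\[
\mathsf s_\tau\geq-\lambda\sigma_\tau,\qquad \mathsf m_\tau\geq-\frac{2\lambda\sigma_\tau}N\,I .
\]
Consequently
\begin{align}
\hs{\mathsf s}+\hs{\mathsf m-\mathsf m_\tau}\leq\eta_0&\implies Q\leq2\lambda\sigma_\tau/N,\label{eq:good1}\\
\hs{\mathsf s-\mathsf s_\tau}+\hs{\mathsf m-\mathsf m_\tau}\leq\eta_0&\implies Q\leq3\lambda\sigma_\tau .\label{eq:good2}
\end{align}
From~\eqref{eq:green} and~\eqref{eq:wick} we obtain
\[
\E\hs{\mathsf s}^2\leq C\lambda^2/N,\qquad
\E\hs{\mathsf s-\mathsf s_\tau}^2+\E\hs{\mathsf m-\mathsf m_\tau}^2\leq C\lambda^2\tau^{1/4}.
\]
These are Hilbert-space-valued polynomials of degree two, so~\eqref{eq:chaos} applies to them.

Use~\eqref{eq:good1} with $\tau=N^{-4}$, and~\eqref{eq:good2} with $\tau=N^{-4}e^{-8r}$ for $r=0,1,2,\dots$ Since $\sigma_\tau\leq C(1+\log(1/\tau))$, we find
\[
\nu\big(Q>C\lambda\ell/N\big)\leq Ce^{-cT},\qquad
\nu\big(Q>C\lambda(\ell+r)\big)\leq C\exp(-cTe^r).
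\]
Splitting the integral according to these levels gives
\[
\int e^{qQ}\diff\nu\leq e^{Cq\lambda\ell/N}+C\sum_{r\geq0}\exp\big(Cq\lambda(\ell+r+1)-cTe^r\big).
\]
If $c_0$ is small enough, each exponent in the sum is at most $-cTe^r/2$. As $T\geq1$, the sum is bounded by a universal constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
By construction, \eqref{eq:ass1} holds for every $\eta\geq\eta_0$. Theorem~\ref{thm:ngs} with $\Theta=qQ$ and Lemma~\ref{lem:tail} give
\[
\int Qf^2\diff\mu\leq C\Big(\frac{(1+\lambda)^2}q+\frac{\lambda\ell}N\Big)\Big(\cE(f)+\int f^2\diff\mu\Big).
\]
We have $\lambda\ell/N\leq C\eta_0$ and
\[
\frac{(1+\lambda)^2}q=\frac{\lambda^2(1+\lambda)^2\ell}{c_0\eta_0\sqrt N}=\frac{\eta_0\,\ell N^{-1/10}}{c_0}\leq C\eta_0 .
\]
This proves~\eqref{eq:ass2} with $\eta=C_2\eta_0$.
\end{proof}

\section{The infinite-volume theory}\label{sec:limit}

We assume~\eqref{eq:eps} throughout this section. Theorem~\ref{thm:criterion} then applies on every lattice and for every cutoff $g$.

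\subsection{Removal of the cutoffs}

\begin{lemma}\label{lem:moments}
Let $B$ be small, and let $Y$ be a polynomial of degree at most $n$ in $\phi|_B$ with values in a finite-dimensional Hilbert space. Then
\[
\int|Y|^2\diff\mu\leq C_{n,\lambda}\int|Y|^2\diff\nu .
\]
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Normalize $\int|Y|^2\diff\nu=1$, and let $F=(1+|Y|^2)^{1/2}$. By~\eqref{eq:chaos}, we may apply Theorem~\ref{thm:ngs} with $f=1$ and $\Theta$ a small multiple of $|Y|^{2/n}$. It follows that the median of $F$ under $\mu$ is at most $C_{n,\lambda}$.

The polynomial $Y'=(DY)G^{1/2}$ has degree at most $n-1$, depends only on $\phi|_B$, and satisfies $\int\norm{Y'}_{\mathrm{HS}}^2\diff\nu\leq n$. Moreover $\norm{\nabla F}_{-1}\leq\norm{Y'}_{\mathrm{HS}}$. The Poincar\'e inequality~\eqref{eq:poincare} and the induction hypothesis therefore bound $\Var_\mu(F)$. The median and the variance together bound the second moment.
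\end{proof}

\begin{lemma}\label{lem:cutoff}
Let $F\in\cP$ depend only on $\phi|_K$, with $\norm{\nabla F}_{-1}\leq1$. Let $\mu$ and $\mu'$ be the lattice measures of two cutoffs $g$ and $g'$ that agree within distance $R$ of $K$. Then
\[
\Big|\int F\diff\mu-\int F\diff\mu'\Big|\leq C_{\lambda,\operatorname{diam}K}\,e^{-R/8}.
\]
\end{lemma}

\begin{proof}
Let $\mu_t$ be the measure with cutoff $(1-t)g+tg'$. Then
\[
\frac{\diff}{\diff t}\int F\diff\mu_t=-\sum_j\Cov_{\mu_t}(F,V_j'),\qquad V_j'=\int_{B_j}(g'-g)\,v(\phi)\diff x .
\]
Since $V_j'$ lies in the fourth chaos, \eqref{eq:wick} gives $\int\norm{\nabla V_j'}_{-1}^2\diff\nu=4\int(V_j')^2\diff\nu\leq C\lambda^2$. By Lemma~\ref{lem:moments}, $\mn{\nabla V_j'}\leq C_\lambda$ under $\mu_t$.

Let $d_j=\dist(K,B_j)$, and apply~\eqref{eq:cov} with $\omega=\exp(\frac14\min(\dist(\cdot,K),d_j))$. This weight equals $1$ on $K$ and $e^{d_j/4}$ on $B_j$, so the $j$th covariance is at most $C_\lambda e^{-d_j/4}$ in absolute value. Only cells with $d_j\geq R-2$ contribute, and the claim follows by summation.
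\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:lattice}, the estimate of Lemma~\ref{lem:cutoff} passes to the measures $\mu_g$ and cylinder functions. Hence $\int F\diff\mu_{g_k}$ converges, and the limit does not depend on the sequence $(g_k)$.

The field is centred by symmetry, so~\eqref{eq:poincare} gives $\int\phi(h)^2\diff\mu_g\leq2\norm h_{-1}^2$. The limiting characteristic functional is therefore continuous, and Minlos' theorem yields $\mu_\infty$. Invariance under $O(N)$ is inherited from $\mu_g$. Euclidean invariance holds because a Euclidean motion maps a sequence of cutoffs to one that again equals $1$ on balls exhausting the plane. For a reflection-symmetric $g$ the measure $\mu_g$ is reflection positive~\cite[Chapters~6 and~10]{GJ}, and this property passes to the limit. This proves~(i).

Combining Lemmas~\ref{lem:cutoff} and~\ref{lem:lattice} also shows that the periodic lattice measures with $g=1$ converge to $\mu_\infty$ as $\delta\to0$ and $L\to\infty$. Their two-point functions converge as well, since~\eqref{eq:poincare} bounds the fourth moments of $\phi(h)$ uniformly.

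For~(ii), we may assume that the strip is $\{0<x_1<r\}$ and that $F_1$ is supported to its left. Let $K_1$ be the projection of the support of $F_1$ to the first coordinate. On a large torus, take
\[
\omega(x)=\exp\big(a\min(\dist(x_1,K_1),r)\big).
\]
This weight equals $1$ on the support of $F_1$ and $e^{ar}$ on the support of $F_2$. Moreover $b(\omega)\leq4\delta^{-2}\sinh^2(a\delta/2)$, which tends to $a^2$. Thus~(ii) is the limit of~\eqref{eq:cov}.

Finally, let $F$ be a cylinder function supported in $\{x_1>0\}$, with mean zero. In the Osterwalder--Schrader Hilbert space, $\ip{F}{e^{-tH}F}$ is the covariance of the reflection of $F$ with its translate by $te_1$. By~(ii) this is $O(e^{-at})$ for every $a<\sqrt{1-\eps}$. The spectral measure of $F$ is therefore supported in $[\sqrt{1-\eps},\infty)$. Such vectors are dense in the orthogonal complement of the vacuum, which proves~(iii).
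\end{proof}

\subsection{The one-particle pole}\label{sec:pole}

We now take $g=1$, and write $\E$ for the expectation under the lattice measure $\mu$. Let $S$ be the covariance operator of $\mu$. By translation and $O(N)$ invariance, $\E\Hess V=s\,\mathrm{Id}$ for some $s\in\R$. Define the self-energy
\[
\Sigma=A+s-S^{-1}.
\]
The next lemma shows that $\Sigma$ is small and decays faster than $S$.

\begin{lemma}\label{lem:self}
We have $|s|\leq C_\lambda N^{-1/2}$. If $\vartheta\coloneqq\min(\frac12,\,2-3\eps-b(\omega))$ is positive, then
\[
\norm{\omega\Sigma k}\leq\frac{C_\lambda}{\vartheta N}\norm{\omega k}\qquad\text{for all }k\in\cH .
\]
\end{lemma}

\begin{proof}
Let $k\in\cH$ be supported in a small set. By~\eqref{eq:derivs} and Wick's formula,
\[
\int\norm{\Hess V\,k}_{-1}^2\diff\nu\leq\frac{C\lambda^2}N\iint G(x,y)^3|k(x)||k(y)|\diff x\diff y\leq\frac{C\lambda^2}N\norm k^2 .
\]
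Lemma~\ref{lem:moments} transfers this bound to $\mu$. For general $k$ we write $\Hess V\,k=\sum_j\chi_j(\Hess V\,\chi_jk)$ and use the second inequality in~\eqref{eq:partition}. With $W=\Hess V-s$, this gives
\begin{equation}\label{eq:W}
s^2\norm k_{-1}^2+\mn{Wk}^2=\mn{\Hess V\,k}^2\leq\frac{C_\lambda}N\norm k^2 .
\end{equation}
The bound on $s$ follows by taking $k$ constant in $x$.

Given $k$, regard $S^{-1}k$ as a vector field independent of $\phi$, and let $X=\cL^{-1}S^{-1}k$. By~\eqref{eq:HS} we have $\E X=k$. Put $X^\perp=X-k$ and $Y=\omega X^\perp$. We test the equation $\cL X=S^{-1}k$ first against a deterministic $k'$, and then against $\omega^2X^\perp$:
\[
\ip{\Sigma k}{k'}=-\E\ip{X^\perp}{Wk'},\qquad
\cQ(X^\perp,\omega^2X^\perp)=-\E\ip{W\omega k}{Y}.
\]
Since $Y$ has mean zero, \eqref{eq:poincare} gives $\E\norm{DY}_{\mathrm{HS}}^2\geq(1-\eps)\E\norm Y^2$. Together with~\eqref{eq:form}, this shows that $\cQ(X^\perp,\omega^2X^\perp)\geq\vartheta\,\E\norm Y_1^2$. Hence $(\E\norm Y_1^2)^{1/2}\leq\vartheta^{-1}\mn{W\omega k}$. For any $k''\in\cH$ we conclude that
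\[
|\ip{\omega\Sigma k}{k''}|=|\E\ip{Y}{Wk''}|\leq\vartheta^{-1}\mn{W\omega k}\,\mn{Wk''},
\]
and it remains to apply~\eqref{eq:W} twice.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pole}]
Choose $\sqrt\theta<r<a<\sqrt2$. Constants in this proof may depend on $\lambda$ and $\theta$. Let $\omega(x)=\exp(a\dist(x_1,L\Z))$. For large $N$ and small $\delta$, Lemma~\ref{lem:self} applies with $\vartheta\geq c$.

Fix $\zeta\in C_c^\infty(\R)$ whose Fourier transform satisfies $|\hat\zeta|\geq1/2$ on the complex disc of radius $2$. Let $k(x)=\zeta(x_1)\mathbf e$, where $\mathbf e\in\R^N$ is a unit vector. By symmetry $\Sigma k=\psi(x_1)\mathbf e$ for a scalar function $\psi$. The lemma gives
\[
\delta\sum_{-L/2\leq x_1<L/2}e^{2a|x_1|}\psi(x_1)^2\leq CN^{-2}.
\]
Hence the entire function $\hat\psi(p)=\delta\sum_{x_1}e^{-ipx_1}\psi(x_1)$ is bounded by $C/N$ on the disc $|p|\leq r$. For $p\in\frac{2\pi}L\Z$, the definition of $\Sigma$ reads
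\begin{equation}\label{eq:symbol}
\hat\psi(p)=\hat\zeta_\delta(p)\Big(\frac4{\delta^2}\sin^2\frac{\delta p}2+1+s-\frac1{\hat S_{\delta,L}(p,0)}\Big),
\end{equation}
where $\hat\zeta_\delta$ and $\hat S_{\delta,L}$ are the lattice Fourier transforms.

Let $\delta\to0$ and $L\to\infty$. By Montel's theorem we may pass to a subsequence along which $s$ converges and $\hat\psi$ converges locally uniformly on $|p|<r$. If $p_L\in\frac{2\pi}L\Z$ tends to $p$, then $\hat S_{\delta,L}(p_L,0)\to\hat S(p,0)$. Indeed, pair the plane wave with a fixed test function through $S$, and split it by a smooth partition of unity. Each term converges by the convergence of the two-point functions, and the tails are uniformly summable by~\eqref{eq:cov}.

It follows from~\eqref{eq:symbol} that $p\mapsto1/\hat S(p,0)$ extends holomorphically to $|p|<r$. The extension is even, so it equals $\Gamma(p^2)$ for a function $\Gamma$ holomorphic on $|w|<r^2$, and
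\[
|\Gamma(w)-w-1|\leq CN^{-1/2}.
\]
For large $N$, Rouch\'e's theorem shows that $\Gamma$ has exactly one zero in $|w|<\theta$. This zero is simple and real, and we call it $-M^2$. Then $|M^2-1|\leq CN^{-1/2}$, and Cauchy's estimate gives $|\Gamma'(-M^2)-1|\leq CN^{-1/2}$.

The Stieltjes transform $\int(w+t)^{-1}\varrho(\diff t)$ agrees with $1/\Gamma(w)$ for small $w>0$, and hence on the disc $|w|<\theta$ slit along the negative axis. By the Stieltjes inversion formula, the restriction of $\varrho$ to $[0,\theta)$ is an atom at $M^2$ of mass $z=1/\Gamma'(-M^2)$.
\end{proof}

\appendix

\section{Weighted estimates on the lattice}\label{app:weights}

Divide the torus into $\lceil L\rceil^2$ congruent half-open squares, and let the cells $B_j$ be their intersections with $\Lambda$. Choose functions $\chi_j$ with $\sum_j\chi_j^2=1$ and universally bounded Lipschitz constants, such that $\chi_j$ vanishes at distance more than $2$ from $B_j$. The cells and the supports of the $\chi_j$ are small sets, and the supports have bounded overlap. The discrete product rule gives the first of the following bounds, and the second is its dual:
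\begin{equation}\label{eq:partition}
\sum_j\norm{\chi_jh}_1^2\leq C\norm h_1^2,\qquad
\Big\|\sum_j\chi_jk_j\Big\|_{-1}^2\leq C\sum_j\norm{k_j}_{-1}^2 .
\end{equation}

\begin{lemma}\label{lem:weights}
For every weight $\omega$ and every $h\in\cH$,
\begin{equation}\label{eq:CT}
\ip{\omega^{-1}h}{A\omega h}\geq\norm h_1^2-b(\omega)\norm h^2 .
\end{equation}
If $b(\omega)\leq1/4$, then for every $k\in\cH$,
\[
\norm{\omega^{-1}G\omega k}_1\leq2\norm k_{-1},\qquad \ip{\omega^{-1}G\omega k}{k}\geq c\norm k_{-1}^2 .
\]
\end{lemma}

\begin{proof}
Let primes denote values at $x+\delta e_i$, and let $\rho=\omega'/\omega$. Then
\[
(\omega'h'-\omega h)\cdot(h'/\omega'-h/\omega)=|h'-h|^2-(\rho+\rho^{-1}-2)\,h\cdot h' .
\]
Since $\rho+\rho^{-1}-2=4\sinh^2(\frac12\log\rho)$, summation over the edges gives~\eqref{eq:CT}.

If $b(\omega)\leq1/4$, then $\rho^{\pm1}$ and $(\rho^{\pm1}-1)/\delta$ are bounded. The product rule then shows that $\norm{\omega^{-1}A\omega h}_{-1}\leq C\norm h_1$. Given $k$, put $h=\omega^{-1}G\omega k$, so that $k=\omega^{-1}A\omega h$. By~\eqref{eq:CT},
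\[
\ip hk\geq\tfrac34\norm h_1^2\geq c\norm k_{-1}^2,
\]
and both claims follow.
\end{proof}

\section{Wick ordering and stochastic estimates}\label{app:wick}

In this appendix $\E$ and $\Prob$ refer to the Gaussian field. For $0<\tau\leq1$ let $G_\tau=\int_\tau^\infty e^{-tA}\diff t$ and $\sigma_\tau=G_\tau(x,x)$. On an enlarged probability space we write $\phi$ as the sum of a Gaussian field $\phi_\tau$ with covariance $G_\tau$ and an independent field with covariance $G-G_\tau$. Polynomials in $\phi_\tau$ are Wick ordered with $\sigma_\tau$, so they are the conditional expectations of the corresponding Wick polynomials in $\phi$.

The kernel of $e^{-tA}$ is nonnegative and has integral $e^{-t}$. Its Fourier series shows that it is at most $Ce^{-t}(1+t^{-1})$. Its $L^4$ norm is therefore at most $Ce^{-t}(1+t^{-3/4})$. Integration in $t$ and H\"older's inequality yield $0\leq G_\tau\leq G$ pointwise, and
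\begin{equation}\label{eq:green}
\begin{gathered}
\sigma_\tau\leq C\big(1+\log(1/\tau)\big),\qquad
\int\big(G(x,y)^3+G(x,y)^4\big)\diff y\leq C,\\
\int G(x,y)^3(G-G_\tau)(x,y)\diff y\leq C\tau^{1/4}.
\end{gathered}
\end{equation}
Wick's formula gives
\begin{equation}\label{eq:wick}
\begin{aligned}
\E\big[\wick{|\phi(x)|^2}\,\wick{|\phi(y)|^2}\big]&=2N\,G(x,y)^2,\\
\E\tr\big[\wick{\phi(x)\otimes\phi(x)}\,\wick{\phi(y)\otimes\phi(y)}\big]&=N(N+1)\,G(x,y)^2,\\
\E\big[\wick{|\phi(x)|^4}\,\wick{|\phi(y)|^4}\big]&=8N(N+2)\,G(x,y)^4 .
\end{aligned}
\end{equation}
For the difference between one of these polynomials in $\phi$ and in $\phi_\tau$, the same formulas hold with $G^n$ replaced by $G^n-G_\tau^n\leq nG^{n-1}(G-G_\tau)$.

Finally, let $Y$ be a Gaussian polynomial of degree at most $n$ with values in a Hilbert space. Hypercontractivity~\cite{Gross} implies the dimension-free tail bound
\begin{equation}\label{eq:chaos}
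\Prob\big(|Y|>t\,(\E|Y|^2)^{1/2}\big)\leq C_n\exp(-c_nt^{2/n}).
\end{equation}

The following is Nelson's estimate~\cite{Nel}. We include the proof because we need it uniformly in $N$.

\begin{lemma}\label{lem:nelson}
Let $\tilde g\colon\Lambda\to[0,1]$ be supported in a small set, and let $\tilde V=\int\tilde g\,v(\phi)\diff x$. Then $\log\E e^{-q\tilde V}\leq C(1+q\lambda)^2$ for all $q>0$.
\end{lemma}

\begin{proof}
Let $\tilde V_\tau$ be the corresponding Wick polynomial in $\phi_\tau$. We have
\[
\wick{|\phi_\tau|^4}=\big(|\phi_\tau|^2-(N+2)\sigma_\tau\big)^2-2(N+2)\sigma_\tau^2 .
\]
The prefactor $\lambda/(4N)$ compensates the factor $N+2$, so $\tilde V_\tau\geq-C\lambda\sigma_\tau^2$. By~\eqref{eq:green} and~\eqref{eq:wick}, it also compensates the variance:
\begin{equation}\label{eq:rate}
\E(\tilde V-\tilde V_\tau)^2\leq C\lambda^2\tau^{1/4}.
\end{equation}
Take $\tau=e^{-r}$ with $r\geq1$. Then~\eqref{eq:chaos} gives $\Prob(-\tilde V>C\lambda r^2)\leq C\exp(-ce^{r/16})$. In particular $\Prob(-\tilde V>\lambda t)\leq Ce^{-t^2}$ for all $t>0$, which implies the claim.
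\end{proof}

\begin{lemma}[Lattice approximation]\label{lem:lattice}
Fix $N$, $\lambda$, a cutoff $g\in C_c(\R^2;[0,1])$, and a cylinder function $F$. Identify the torus with a square centred at the origin, and restrict $g$ and the test functions to $\Lambda$. Then $\int F\diff\mu\to\int F\diff\mu_g$ as $\delta\to0$ and $L\to\infty$.
\end{lemma}

\begin{proof}
This is the classical argument of~\cite{GRS}. For fixed $\tau$, the joint covariances of $\phi(h_i)$ and $\phi_\tau(x)$ converge locally uniformly to their counterparts on the plane, and $\phi_\tau$ is mean-square equicontinuous. Hence $(\phi(h_1),\dots,\phi(h_k),V_\tau)$ converges in law.

The bound~\eqref{eq:rate} is uniform in the lattice and also holds on the plane, so we may replace $V_\tau$ by $V$. Lemma~\ref{lem:nelson} and H\"older's inequality, applied to the boundedly many cells that meet the support of $g$, bound $e^{-V}$ in $L^2(\nu)$. Therefore $\E[Fe^{-V}]$ and $\E e^{-V}\geq1$ both converge to their continuum values.
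\end{proof}

\begin{thebibliography}{99}

\bibitem{Aida} S.~Aida. Semiclassical limit of the lowest eigenvalue of a Schr\"odinger operator on a Wiener space. \emph{J. Funct. Anal.} 203, 2003.

\bibitem{BDL} N.~Barashkov, G.~Di Ges\`u, and P.~Laarne. $L^2$ convergence rates for singular stochastic wave dynamics. arXiv preprint, October 2026.

\bibitem{BrDG} M.~Brooks and G.~Di Ges\`u. Sharp tunneling estimates for a double-well model in infinite dimension. arXiv:1911.03187.

\bibitem{CLW} Y.~Cao, J.~Lu, and L.~Wang. On explicit $L^2$-convergence rate estimate for underdamped Langevin dynamics. \emph{Arch. Ration. Mech. Anal.} 247, 2023.

\bibitem{CJP} S.~Coleman, R.~Jackiw, and H.~D. Politzer. Spontaneous symmetry breaking in the $O(N)$ model for large $N$. \emph{Phys. Rev. D} 10, 1974.

\bibitem{CT} J.-M. Combes and L.~Thomas. Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators. \emph{Comm. Math. Phys.} 34, 1973.

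\bibitem{Cze} A.~Czernik. Uniqueness of invariant measures for mean-field stochastic damped wave and heat equations. arXiv:2611.19914.

\bibitem{CLL} A.~Czernik, R.~Liu, and S.~Liu. On the Smoluchowski--Kramers approximation for the hyperbolic $O(N)$ linear sigma model and its mean-field limit. arXiv:2606.15214.

\bibitem{DS} M.~G. Delgadino and S.~A. Smith. Mass generation for the two dimensional $O(N)$ linear sigma model in the large $N$ limit. arXiv preprint, 2026.

\bibitem{DMS} J.~Dolbeault, C.~Mouhot, and C.~Schmeiser. Hypocoercivity for linear kinetic equations conserving mass. \emph{Trans. Amer. Math. Soc.} 367, 2015.

\bibitem{GJ} J.~Glimm and A.~Jaffe. \emph{Quantum Physics: A Functional Integral Point of View}. Second edition, Springer, 1987.

\bibitem{GJS} J.~Glimm, A.~Jaffe, and T.~Spencer. The Wightman axioms and particle structure in the $P(\varphi)_2$ quantum field model. \emph{Ann. of Math.} 100, 1974.

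\bibitem{Gross} L.~Gross. Logarithmic Sobolev inequalities. \emph{Amer. J. Math.} 97, 1975.

\bibitem{GRS} F.~Guerra, L.~Rosen, and B.~Simon. The $P(\phi)_2$ Euclidean quantum field theory as classical statistical mechanics. \emph{Ann. of Math.} 101, 1975.

\bibitem{HN} B.~Helffer and F.~Nier. \emph{Hypoelliptic Estimates and Spectral Theory for Fokker--Planck Operators and Witten Laplacians}. Lecture Notes in Math. 1862, Springer, 2005.

\bibitem{HS} B.~Helffer and J.~Sj\"ostrand. On the correlation for Kac-like models in the convex case. \emph{J. Stat. Phys.} 74, 1994.

\bibitem{Joh} J.~Johnsen. On the spectral properties of Witten-Laplacians, their range projections and Brascamp--Lieb's inequality. \emph{Integral Equations Operator Theory} 36, 2000.

\bibitem{Kop} C.~Kopper. Mass generation in the large $N$-nonlinear $\sigma$-model. \emph{Comm. Math. Phys.} 202, 1999.

\bibitem{Kup1} A.~Kupiainen. On the $1/n$ expansion. \emph{Comm. Math. Phys.} 73, 1980.

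\bibitem{Kup2} A.~Kupiainen. $1/n$ expansion for a quantum field model. \emph{Comm. Math. Phys.} 74, 1980.

\bibitem{Nel} E.~Nelson. A quartic interaction in two dimensions. In \emph{Mathematical Theory of Elementary Particles}, MIT Press, 1966.

\bibitem{Pol} A.~M. Polyakov. Interaction of Goldstone particles in two dimensions. Applications to ferromagnets and massive Yang--Mills fields. \emph{Phys. Lett. B} 59, 1975.

\bibitem{SSZZ} H.~Shen, S.~A. Smith, R.~Zhu, and X.~Zhu. Large $N$ limit of the $O(N)$ linear sigma model via stochastic quantization. \emph{Ann. Probab.} 50, 2022.

\bibitem{Sj} J.~Sj\"ostrand. Correlation asymptotics and Witten Laplacians. \emph{St. Petersburg Math. J.} 8, 1997.

\end{thebibliography}

\end{document}
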